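\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\tO}{\widetilde O}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{The low-density Fermi gas beyond the Huang--Yang formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state energy density of a dilute gas of spin $1/2$ fermions up to and including the order $\rho^{8/3}$, one order beyond the Huang--Yang correction. We prove matching upper and lower bounds for every nonnegative radial interaction of finite range and every ratio of the spin densities. In particular, the Huang--Yang formula holds for hard spheres, with an error $O(\rho^{8/3})$. Both bounds follow from one representation of the energy as a constant plus two squares. The trial state is of coupled cluster type, and hard cores are handled by deleting close pairs of particles at random.
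\end{abstract}

\tableofcontents

\section{Introduction and main result}

The first three terms in the low-density expansion of the energy of a Fermi gas were predicted by Huang and Yang \cite{HY} for hard spheres. Their formula has recently been proved for square-integrable interactions \cite{GHNS1,GHNS2}. For bosons, the analogous Lee--Huang--Yang formula is now known for hard spheres as well \cite{FS,BBCOS}. In this paper we remove the integrability assumption for fermions, and we derive the next term of the expansion.

Let $\Lambda$ be the three-dimensional torus of side $L$. We consider
\begin{equation}
H_N=-\sum_{j=1}^N\Delta_{x_j}+\sum_{i<j}V(x_i-x_j)
\end{equation}
as a quadratic form on $\bigwedge^NL^2(\Lambda,\mathbb C^2)$, with $V$ periodized. Let $E_L(N_\up,N_\dn)$ be its ground state energy on the subspace $\mathfrak h(N_\up,N_\dn)$ with $N_\sigma$ particles of spin $\sigma$, and let
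\begin{equation}\label{eq:e}
e(\rho_\up,\rho_\dn)=\lim_{L\to\infty,\ N_\sigma/L^3\to\rho_\sigma}L^{-3}E_L(N_\up,N_\dn).
\end{equation}
At densities well below close packing this limit exists, is locally uniform, and defines a continuous convex function \cite{Rue,Rob}. We write $\rho=\rho_\up+\rho_\dn$, $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and $k_F=\max(k_\up,k_\dn)$.

For equal spin densities the Huang--Yang formula reads
\begin{equation}\label{eq:HY}
e(\rho/2,\rho/2)=\tfrac35(3\pi^2)^{\frac23}\rho^{\frac53}+2\pi a\rho^2+\tfrac4{35}(11-2\log2)(9\pi)^{\frac23}a^2\rho^{\frac73}+o(\rho^{\frac73}),
\end{equation}
where $a$ is the scattering length. The first two terms are due to Lieb, Seiringer and Solovej \cite{LSS}; see \cite{FGHP,Gia1,Gia2} for later refinements. Giacomelli, Hainzl, Nam and Seiringer obtained the third term for $V\in L^2$. Their upper bound \cite{GHNS1} has an error $O(\rho^{7/3+1/9})$. Their lower bound \cite{GHNS2} has an error $O(\rho^{7/3+1/120})$ and assumes comparable spin densities. For positive temperature see \cite{CWZ}, and for an upper bound in two dimensions see \cite{HSS}. For hard spheres in three dimensions, the best upper bound known to us is that of Lauritsen \cite{Lau}, which stops just short of the order $\rho^{7/3}$. The order $\rho^{8/3}$ has been reached only for the fully polarized gas \cite{LS1,LS2}, where it is the leading interaction term.

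\begin{assumption}\label{asu}
The potential $V:\R^3\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>R$.
\end{assumption}

Three two-body quantities enter the result. The $s$- and $p$-wave scattering lengths are given by
\begin{equation}\label{eq:a}
8\pi a=\min_{1-f\in\dot H^1}\int\big(2|\nabla f|^2+Vf^2\big),\qquad
8\pi a_p^3=\min_{x_j-\zeta_j\in\dot H^1}\int\big(2|\nabla(x_j-\zeta_j)|^2+V\zeta_j^2\big).
\end{equation}
From now on $f$ and $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ denote the minimizers. The effective range $r_e$ is given by
\begin{equation}\label{eq:re}
2\pi a^2r_e=\int_{\R^3}\big[(1-a/|x|)^2-f(x)^2\big]dx.
\end{equation}
For hard spheres, $a_p=a$ and $r_e=2a/3$.

We also need two integrals. Write $\int_k=(2\pi)^{-3}\int_{\R^3}dk$. For momenta with $k+l=r+r'$, let
\[
\omega=\frac{\ind(|r|\le k_\up<|k|)\,\ind(|r'|\le k_\dn<|l|)}{k^2+l^2-r^2-r'^2},\qquad
\gamma(r,r')=\int_k\Big(\omega-\frac2{|k-l|^2}\Big),
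\]
where we set $\gamma=0$ unless $|r|\le k_\up$ and $|r'|\le k_\dn$. Define
\begin{equation}\label{eq:I}
\begin{split}
I_2&=-\int_{r,r'}\gamma,\\
I_3&=\int_{r,r'}\gamma^2+\int_{k,l}\Big(\int_r\omega\Big)^2-\int_{r,l}\Big(\int_{r'}\omega\Big)^2-\int_{r',k}\Big(\int_r\omega\Big)^2.
\end{split}
\end{equation}
In each term the fourth momentum is fixed by $k+l=r+r'$. These integrals are finite, and homogeneous in $(\rho_\up,\rho_\dn)$ of degree $7/3$ and $8/3$, respectively. The quantity $(8\pi a)^2I_2$ is the Huang--Yang term $a^2\rho_\up^{7/3}F(\rho_\dn/\rho_\up)$ of \cite{GHNS1} (see Appendix~\ref{app:int}).

\begin{theorem}[Four-term expansion]\label{thm}
There are universal constants $c,C>0$ such that, for every $V$ as in Assumption~\ref{asu} and all $\rho_\up,\rho_\dn\ge0$ with $k_FR\le c$,
\begin{equation}
|e(\rho_\up,\rho_\dn)-e_*|\le Ck_F^5\,(k_FR)^{3+\frac19},
\end{equation}
where
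\begin{align}
e_*&=\tfrac35(6\pi^2)^{\frac23}\big(\rho_\up^{\frac53}+\rho_\dn^{\frac53}\big)+8\pi a\rho_\up\rho_\dn+(8\pi a)^2I_2+e_3,\\
e_3&=(8\pi a)^3I_3+\tfrac{3\pi}5(a^2r_e+2a_p^3)(k_\up^2+k_\dn^2)\rho_\up\rho_\dn+\tfrac{12\pi}5a_p^3\big(k_\up^2\rho_\up^2+k_\dn^2\rho_\dn^2\big).
\end{align}
In particular $e=e_*+O(\rho^{8/3+1/27})$, and \eqref{eq:HY} holds for all such $V$, including hard spheres, with an error $O(\rho^{8/3})$.
\end{theorem}

The term $e_3$ is of order $\rho^{8/3}$, and it is the first one that is not determined by $a$. Its formal computation goes back to \cite{DM,AE,Ef}; see \cite{CW} for unequal densities. The integral $I_3$ collects the third-order ladder and particle-hole diagrams. For equal densities,
\[
e_3=\rho k_F^5\Big(c_3a^3+\frac{a^2r_e}{10\pi}+\frac{3a_p^3}{5\pi}\Big),
\]
and the physics literature gives $c_3\approx0.0182$ \cite[Eq.~(14)]{WDS}. We have not recomputed this number. For $\rho_\dn=0$ we recover the term found in \cite{LS1,LS2}. We do not claim that the exponent $1/9$ is optimal: the remainder is expected to be $O(\rho^3)$ \cite{WDS}, and this we do not prove.

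The proof uses several earlier ideas. From \cite{GHNS1} we take the regularized Bethe--Goldstone denominators \cite{BG} and their factorization by a time integral. Completing squares with modified annihilation operators is the method of \cite{GHNS2}; see also \cite{CHN,Has}. The non-unitary exponential in our trial state is the coupled cluster ansatz \cite{CK}. Jastrow factors were used to soften hard cores in \cite{BCOPS,FGJMO,HSS}, and hard cores were replaced by large integrable potentials in \cite{FS}.

There are three main new steps. First, we keep the squares and use them to evaluate the remaining terms of the Hamiltonian, uniformly in the strength of $V$. Second, our trial state satisfies exact algebraic relations that evaluate the same squares, so no expansion of its norm is needed. Third, we normalize the Jastrow factor by deleting particles, which works directly in the thermodynamic limit.

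\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:main} fixes the notation and states four propositions. After the preliminary bounds of Section~\ref{sec:prel}, these are proved in Sections~\ref{sec:square}--\ref{sec:del}. Section~\ref{sec:concl} deduces Theorem~\ref{thm}. The appendices treat the scattering solutions and the integrals \eqref{eq:I}.

\section{Main ingredients in the proof}\label{sec:main}

\subsection{Units and scattering solutions}

By scaling we assume $k_F=1$. We set
\[
\eps=2R,\qquad K=\eps^{-1/4},
\]
and take $\eps$ smaller than a universal constant. All estimates are for $L$ sufficiently large, depending on $\eps$, $V$ and the densities. Constants $C$ are universal. We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\le C|\log\eps|^CB$.

We call $V$ \emph{soft} if it is supported in $\{|x|\le\eps\}$ and is the sum of a nonnegative radial $L^1$ function and a nonnegative multiple of the surface measure of a centered sphere. Definitions \eqref{eq:a} and \eqref{eq:re} also apply to such $V$. Until Section~\ref{sec:del}, $V$ is soft unless stated otherwise. The following lemma is proved in Appendix~\ref{app:scatt}.

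\begin{lemma}\label{lem:scatt}
If $V$ is soft or satisfies Assumption~\ref{asu}, then $a\le\eps$, $f$ is radial and nondecreasing, $(1-a/|x|)_+\le f\le1$, $\zeta$ is odd, and $|\zeta_j|\le4\eps f$ for $|x|\le2\eps$.

If $V$ is soft, put $g=Vf$, $\varphi=1-f$ and $G(x)=(8\pi|x|)^{-1}$. Then $\varphi=G*g$ and $x_j-\zeta_j=G*(V\zeta_j)$ are continuous, and
\begin{gather}
\int g=8\pi a,\qquad\int x_iV\zeta_j=8\pi a_p^3\delta_{ij},\qquad\int g\varphi=2\int|\nabla\varphi|^2=\int_k\frac{\hat g(k)^2}{2k^2},\label{eq:g}\\
4\pi a^2r_e=\frac1{16\pi}\iint|x-y|\,g(dx)g(dy)-\frac13\int|x|^2g(dx).\label{eq:re2}
\end{gather}
\end{lemma}

\subsection{Particles and holes}

Let $B_\sigma=\{k\in(2\pi/L)\mathbb Z^3:|k|\le k_\sigma\}$ and $N_\sigma=|B_\sigma|$. Let $\Omega$ be the Slater determinant that fills $B_\up$ and $B_\dn$. In terms of the annihilation operators $a_{k\sigma}$ of plane waves, put $c_{k\sigma}=a_{k\sigma}$ for $k\notin B_\sigma$ and $c_{k\sigma}=a^*_{-k,\sigma}$ for $k\in B_\sigma$. These operators satisfy the canonical anticommutation relations and annihilate $\Omega$. We often absorb the spin in the index $k$. The regularized dispersion is
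\[
\xi_{k\sigma}=|k^2-k_\sigma^2|+\eps^4.
\]

A \emph{symbol} is a function $w$ of momentum and spin. We write
\[
c(w)=L^{-3/2}\sum_kw(k)c_k,\qquad\|w\|_p^p=L^{-3}\sum_k|w(k)|^p,\qquad\check w(x)=L^{-3}\sum_kw(k)e^{ik\cdot x},
\]
so that $\|c(w)\|=\|w\|_2$. Let $v_\sigma$ and $u_\sigma$ be the indicator functions of $B_\sigma\times\{\sigma\}$ and $B_\sigma^c\times\{\sigma\}$, and let $v=v_\up+v_\dn$, $u=u_\up+u_\dn$. We call $w$ a \emph{particle} symbol if $w=uw$, and a \emph{hole} symbol if $w=vw$. Fix a smooth radial $\chi$ with $\ind(|k|\le\frac12)\le\chi\le\ind(|k|\le1)$, and put $u^s=u\chi(\cdot/s)$.

Let $\mathbb P$ be the total momentum, and let $O_X=e^{-iX\cdot\mathbb P}Oe^{iX\cdot\mathbb P}$ be the translate of an operator $O$. The field operator is
\[
a_\sigma(X)=p_{X\sigma}+h^*_{X\sigma},\qquad p_{X\sigma}=c(u_\sigma)_X,\qquad h_{X\sigma}=c(v_\sigma)_X.
\]
We omit $X$ when $X=0$. We write $p^K$ when $u$ is replaced by $u^K$.

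We call $\psi\in\mathfrak h(N_\up,N_\dn)$ \emph{admissible} if it is normalized, continuous and in $H^1$, and $\mathbb P\psi=P\psi$ for some $P$. In the following, $\psi$ is always admissible. We put $\D=P-\mathbb P$, so that
\[
O_X\psi=e^{iX\cdot\D}O\psi,\qquad \D c_k\psi=kc_k\psi.
\]
The density of excitations is $n=L^{-3}\sum_k\|c_k\psi\|^2\le1$. We write $n_s$ for the part of this sum with $|k|\ge s$, and $\nu=n+\eps^2$. Conservation of momentum and of $N_\up,N_\dn$ gives
\begin{equation}\label{eq:orth}
\|c(w)\psi\|^2=L^{-3}\sum_k|w(k)|^2\|c_k\psi\|^2\le\|w\|_\infty^2n,\qquad\langle\psi,c(w)c(w')\psi\rangle=0.
\end{equation}

\subsection{The cluster operator}

For a function $w$ on $B_\sigma\times B_\tau$, let
\[
D_{\sigma\tau}[w]=L^{-3}\sum_{r\in B_\sigma,\,r'\in B_\tau}w(r,r')a_{r'\tau}a_{r\sigma}.
\]
Let $\|w\|_\otimes$ be the infimum of $\sum_i\|w_i\|_\infty\|w_i'\|_\infty$ over all decompositions $w(r,r')=\sum_iw_i(r)w'_i(r')$. This norm is submultiplicative, and it dominates $\|w\|_\infty$ and $\|D[w]\|$. With $\kappa=(r-r')/2$, define
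\[
f_\kappa=f+i\kappa\cdot\zeta,\qquad\sF_{\sigma\tau}(x)=D_{\sigma\tau}[f_\kappa(x)].
\]
The operator $\sF$ describes the short-distance behavior of a pair taken from the Fermi sea. Our cluster operator is
\begin{equation}\label{eq:S}
\begin{gathered}
S=\frac1{2L^3}\sum_{\sigma,\tau}\sum_{k+l=r+r'}s_{\sigma\tau}\,a^*_{k\sigma}a^*_{l\tau}a_{r'\tau}a_{r\sigma},\\
s_{\sigma\tau}=-\omega^\eps_{\sigma\tau}\int V(dx)f_\kappa(x)e^{-i(k-l)\cdot x/2},\qquad
\omega^\eps_{\sigma\tau}=\frac{u_\sigma(k)u_\tau(l)v_\sigma(r)v_\tau(r')}{\xi_{k\sigma}+\xi_{l\tau}+\xi_{r\sigma}+\xi_{r'\tau}}.
\end{gathered}
\end{equation}
It contains only the creation operators $c_k^*$. Define
\[
T_k=[c_k,S],\qquad A_k=c_k-T_k.
\]
We define $T(w)$ and $A(w)$ in the same way as $c(w)$. The first identity in \eqref{eq:orth} also holds for $T$ and $A$.

Products of two annihilation operators will be decomposed as
\begin{equation}\label{eq:Xi}
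\begin{gathered}
c(w')c(w)\psi=Y(w',w)\psi+\Xi(w',w),\\
Y(w',w)=\{c(w'),T(w)\},\qquad\Xi(w',w)=c(w')A(w)\psi-T(w)c(w')\psi.
\end{gathered}
\end{equation}
Both $Y$ and $\Xi$ are bilinear and antisymmetric. For the product $p_{-x/2,\tau}p_{x/2,\sigma}$ we denote them by $\Upsilon_{\sigma\tau}(x)$ and $\Xi_{\sigma\tau}(x)$.

\subsection{Key estimates}

Let $\Phi_{\sigma\tau}(x)=a_\tau(-x/2)a_\sigma(x/2)\psi$ and $Z_{\sigma\tau}(x)=\Phi_{\sigma\tau}(x)-\sF_{\sigma\tau}(x)\psi$. The two squares are
\[
\cS=L^{-3}\sum_k\xi_k\|A_k\psi\|^2,\qquad\cV=\frac12\sum_{\sigma,\tau}\int V(dx)\|Z_{\sigma\tau}(x)\|^2.
\]
We split $\cS=\cS^<+\cS^>$ according to $|k|\le6K$ and $|k|>6K$. Put
\[
\sM_{\sigma\tau}(x)=h^*_{-x/2,\tau}p_{x/2,\sigma}+p_{-x/2,\tau}h^*_{x/2,\sigma},
\]
and define $\sM^K$ in the same way with $p^K$. In a low-energy state $Z_{\up\dn}(x)$ should be close to $f(x)\theta$, where
\begin{equation}\label{eq:theta}
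\theta=\sM^K_{\up\dn}(0)\psi-8\pi aD_{\up\dn}[\gamma_L]\psi.
\end{equation}
Here $\gamma_L$ is a finite-volume version of $\gamma$, defined in Lemma~\ref{lem:Gamma}. The vector $\theta$ corresponds to the regular part of the wave function in the pseudopotential method of \cite{HY}. We collect error terms in
\[
\cE=\eps\sqrt{K\cS^<\nu}+\eps^{13/8}\nu+\eps\cS+\eps^{25/8}.
\]

\begin{proposition}[Energy representation]\label{pro:id}
For soft $V$ and admissible $\psi$,
\[
L^{-3}\langle\psi,H_N\psi\rangle=e_*+\cS+\cV-8\pi a\|\theta\|^2+\tO(\cE).
\]
\end{proposition}

The next bound plays the role of Dyson's lemma with a momentum cut-off \cite{Dys,LSS}.

\begin{proposition}[Lower bound on the squares]\label{pro:low}
For bounded soft $V$ and admissible $\psi$,
\[
\cS+\cV-8\pi a\|\theta\|^2\ge\cS^<+\tfrac12\eps^{5/8}\cS^>-\tO(\cE).
\]
\end{proposition}

\begin{proposition}[Trial state]\label{pro:trial}
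Let $V$ be soft with $\int V\le8\pi\eps^{7/8}$. There is an admissible $\psi$ with
\[
n\lesssim\eps^2,\qquad\cS\lesssim\eps^3,\qquad\cS+\cV\le8\pi a\|\theta\|^2+\tO(\eps^{25/8}).
\]
Moreover, for $|x|,|y|\le\eps$ and all spins,
\begin{equation}\label{eq:dens}
\|\Phi_{\sigma\tau}(x)\|\lesssim f(x)+\eps,\qquad\|a_{\sigma_1}(x)a_{\sigma_2}(y)a_{\sigma_3}(0)\psi\|^2\lesssim K^3.
\end{equation}
\end{proposition}

\begin{proposition}[Removing the hard core]\label{pro:del}
Let $V$ satisfy Assumption~\ref{asu} and let $0<\delta<\frac12$. There is a soft $V_\delta$ with scattering solution $\max(f,\delta)$ such that $\int V_\delta\le8\pi\eps/\delta$ and $e_*(V_\delta)\le e_*(V)+C\delta\eps^3$. For every admissible $\psi$, the energy density for $V$ satisfies
\begin{multline}\label{eq:del}
e(\rho_\up,\rho_\dn)\le L^{-3}\langle\psi,H_N(V_\delta)\psi\rangle+C\sum_{\sigma,\tau}\int_{\{f<\delta\}}\|\Phi_{\sigma\tau}(x)\|^2dx\\
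+C\eps^4\sup_{|x|,|y|\le\eps,\ \sigma_i}\|a_{\sigma_1}(x)a_{\sigma_2}(y)a_{\sigma_3}(0)\psi\|^2+o(1)_{L\to\infty}.
\end{multline}
\end{proposition}

\section{Preliminary bounds}\label{sec:prel}

\subsection{Normal ordering}

For large $L$ and all $\lambda>0$,
\begin{equation}\label{eq:count}
L^{-3}\#\{k:\xi_k\le\lambda\}\le C(\lambda+\lambda^{3/2}).
\end{equation}
(The set is empty for $\lambda<\eps^4$.) Hence $\|e^{-t\xi}\|_2\le\alpha_t$ and $\|ve^{-t\xi}\|_2\le\beta_t$, where
\[
\alpha_t=C(t^{-1/2}+t^{-3/4})e^{-t\eps^4/2},\qquad\beta_t=\min(\alpha_t,1),\qquad\int_0^\infty\alpha_t\beta_t\,dt\lesssim1.
\]
Writing the denominator in \eqref{eq:S} as a time integral, we obtain
\begin{equation}\label{eq:vertex}
S=\int_0^\infty dt\int d\mu\int_\Lambda dX\,\big(c(w_1)^*c(w_2)^*c(w_3)^*c(w_4)^*\big)_X.
\end{equation}
The complex measure $\mu$ runs over the spins, the variable $x$, and the seven product terms of $f_\kappa$. Its total mass is at most $C\eps$, by Lemma~\ref{lem:scatt}. The particle legs $w_1,w_2$ have the form $u_\sigma e^{-t\xi}e^{\pm ik\cdot x/2}$. The hole legs $w_3,w_4$ have a definite spin and are bounded by $ve^{-t\xi}$.

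Let $O=c(w_1)\cdots c(w_j)$ and $O'=c(w'_1)\cdots c(w'_j)$, where each leg has a definite spin. Wick's theorem gives
\begin{equation}\label{eq:Wick}
O_X(O'_{X'})^*=\sum_\pi\pm\check m_\pi(X-X')\,(O'_\pi)^*_{X'}(O_\pi)_X.
\end{equation}
The sum runs over partial matchings of the legs of $O$ with those of $O'$. The operators $O_\pi,O'_\pi$ consist of the unmatched legs. The function $m_\pi$ is the convolution of the functions $w_i\overline{w'_{i'}}$ over the matched pairs, and $\check m_\emptyset=1$. A particle leg cannot be matched with a hole leg. Young's inequality and \eqref{eq:orth} give two rules.
\begin{itemize}
\item[(R1)] $\|m_\pi\|_1$ is at most the product of the $2$-norms of the matched legs. If $\pi\ne\emptyset$, then $\|m_\pi\|_\infty$ is at most the same product, with one pair of our choice measured in the sup norm.
\item[(R2)] $\|O_\pi\|$ is at most the product of the $2$-norms of its legs. If $O_\pi\ne1$, then $\|O_\pi\psi\|$ is at most $\sqrt n$ times the same product, with one leg of our choice measured in the sup norm.
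\end{itemize}
We call a leg \emph{free} when it is measured in the sup norm. In \eqref{eq:vertex} a free leg costs at most $1$, any other particle leg costs $\alpha_t$, and any other hole leg costs $\beta_t$.

Normal ordering and \eqref{eq:orth} also give, for a particle symbol $w_0$ and a hole symbol $w_1$,
\begin{align}
|\langle D[w]\psi,D[w']\psi\rangle-\langle D[w]\Omega,D[w']\Omega\rangle|&\le Cn\|w\|_\otimes\|w'\|_\otimes,\label{eq:DD}\\
|\langle c(w_1)^*c(w_0)\psi,D[w]\psi\rangle|&\le Cn\|w_0\|_\infty\|w_1\|_\infty\|w\|_\otimes.\label{eq:MD}
\end{align}
In \eqref{eq:MD} the contracted terms vanish by the second identity in \eqref{eq:orth}.

\subsection{Some operator bounds}

\begin{lemma}\label{lem:T}
\begin{itemize}
\item[(i)] If $w$ is a particle symbol, then $\|T(w)\|\lesssim\eps\|w\|_2$.
\item[(ii)] For all symbols, $\|T(w)\psi\|\lesssim\eps\|w\|_2$ and
\[
\|T(w)c(w')\psi\|\lesssim\eps\big(\|w\|_2\|w'\|_\infty+\|vw\|_2\|w'\|_2\big)\sqrt n.
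\]
\item[(iii)] If $|w|\le\ind(|k|\ge s)$ with $s\ge2$, then $\|T(w)\psi\|\le C\eps s^{-1/2}$.
\item[(iv)] For $s\ge4$, $\|T(u_\sigma)\|+\|T(u^s_\sigma)\|\lesssim\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:vertex}, $T(w)$ is an integral over $dt\,d\mu$ of operators $B=\int\phi(X)O_X^*dX$, where $O$ has three legs and $\|\phi\|_{L^2}\le\|w\|_2$. Since $O$ is odd, the empty matching cancels in $\{B^*,B\}$. By \eqref{eq:Wick} and Plancherel's theorem, for any vector $\Psi$,
\[
\|B\Psi\|^2\le\langle\Psi,\{B^*,B\}\Psi\rangle\le\|w\|_2^2\sum_{\pi\ne\emptyset}\|m_\pi\|_\infty\sup_X\|(O_\pi)_X\Psi\|\sup_X\|(O'_\pi)_X\Psi\|.
\]
If $w$ is a particle symbol, $O$ has only one particle leg. Freeing any matched pair bounds each summand by $\alpha_t^2\beta_t^2\|\Psi\|^2$. This proves (i), and (ii) for particle symbols.

If $w$ is a hole symbol, the same bound holds whenever a particle pair is matched, since we can free that pair. The remaining summand is at most $\sup_X\|(c(w_1)c(w_2))_X\Psi\|^2$. For $\Psi=\psi$ this norm is at most $\alpha_t\min(\alpha_t,\sqrt n)\le\alpha_t\beta_t$. For $\Psi=c(w')\psi$ it is at most
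\[
\alpha_t\min(\alpha_t\|w'\|_\infty,\|w'\|_2)\sqrt n\le\alpha_t\beta_t(\|w'\|_\infty+\|w'\|_2)\sqrt n.
\]
This proves (ii).

In (iii) we have $B\psi=(w\overline{w_i})(\D)O^*\psi$ with $i\in\{1,2\}$. Hence $\|T(w)\psi\|\le C\eps\int e^{-t(s^2-1)}\alpha_t\,dt\le C\eps s^{-1/2}$.

For (iv), the inverse Fourier transform of $(1-\chi(k/s))e^{-t\xi}$ is bounded in $L^1$, uniformly in $t>0$ and $s\ge4$. Indeed, for $ts^2\le1$ it is a heat kernel convolved with a measure of bounded mass. For $ts^2\ge1$ the symbol, as a function of $k/s$, is bounded in Schwartz space. Therefore $\|T(u_\sigma-u^s_\sigma)\|\le C\eps\int\alpha_t\beta_t^2dt\le C\eps$. Together with (i) for $u^4_\sigma$, this gives (iv).
\end{proof}

By (ii) and (iii), $\|T(1)\psi\|\lesssim\eps$. Writing $c_k=A_k+T_k$, we obtain for $s\ge2$ and $\eps^2\le\lambda\le1$
\begin{gather}
n_s\le C\Big(\frac{\cS}{s^2}+\frac{\eps^2}s\Big),\qquad\nu\lesssim\lambda+\frac{\cS^<}\lambda+\cS^>,\label{eq:n}\\
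L^{-3}\sum_{|k|\le K}k^2\|c_k\psi\|^2\le C(n+\cS+\eps^2K).\label{eq:kin}
\end{gather}
In the bound on $\nu$ we used \eqref{eq:count} for the modes with $\xi_k\le\lambda$. In \eqref{eq:kin} we summed (iii) over dyadic shells.

The next lemma lets us replace two annihilation operators by $Y$, although there is no gap at the Fermi surface.

\begin{lemma}\label{lem:Xi}
If $|w|,|w'|\le\ind(|k|\le6K)$, then
\[
\|\Xi(w',w)\|\lesssim\mathfrak e:=\sqrt{K\cS^<}+\eps K^{3/2}\sqrt n.
\]
\end{lemma}

Note that $\eps\,\mathfrak e\sqrt\nu\le\cE$.

\begin{proof}
By bilinearity and antisymmetry,
\[
\Xi(w',w)=\int_0^\infty\big[\Xi(e^{-t\xi}w',\xi e^{-t\xi}w)-\Xi(e^{-t\xi}w,\xi e^{-t\xi}w')\big]dt.
\]
It suffices to treat the first term, to which we apply \eqref{eq:Xi}. By the Cauchy--Schwarz inequality in $t$ and \eqref{eq:count},
\[
\int_0^\infty\|e^{-t\xi}w'\|_2\|A(\xi e^{-t\xi}w)\psi\|\,dt\le\Big(L^{-3}\sum_{|k|\le6K}\frac1{\xi_k}\Big)^{1/2}\sqrt{\cS^<}\lesssim\sqrt{K\cS^<}.
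\]
For the term containing $T$ we use Lemma~\ref{lem:T}(ii). We have $\|\xi e^{-t\xi}w\|_2\le C\min(K^{7/2},\alpha_{t/2}/t)$, whose integral is at most $CK^{3/2}$. Also $\int\|v\xi e^{-t\xi}\|_2dt\le C$ and $\|w'\|_2\le CK^{3/2}$. This gives the second term in $\mathfrak e$.
\end{proof}

\subsection{The Bethe--Goldstone kernel}

By \eqref{eq:S}, $\Upsilon_{\sigma\tau}(x)=-D_{\sigma\tau}[\Gamma*(Vf_\kappa)(x)]$, where
\[
\Gamma(x)=L^{-3}\sum_{k+l=r+r'}\omega^\eps_{\sigma\tau}\,e^{i(k-l)\cdot x/2}
\]
is regarded as a function of $(r,r')\in B_\sigma\times B_\tau$.

\begin{lemma}\label{lem:Gamma}
There are $\gamma_L$ and $\gamma_L'$ with $\|\gamma_L\|_\otimes+\|\gamma_L'\|_\otimes\lesssim1$ such that, for $|x|\le3\eps$,
\[
\Big\|\Gamma(x)-G(x)+\frac{\kappa^2|x|}{16\pi}-\gamma_L-\gamma'_L\cdot x\Big\|_\otimes\lesssim\eps^2.
\]
The function $\gamma_L$ is real, and symmetric in $r,r'$ if $\sigma=\tau$. For $(\sigma,\tau)=(\up,\dn)$ it converges uniformly, as $L\to\infty$, to the function $\gamma$ with $4\eps^4$ added to the denominator of $\omega$.
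\end{lemma}

\begin{proof}
Call a function of $x$ \emph{regular} if it and its first two derivatives have $\otimes$-norm $\tO(1)$ for $|x|\le1$. For symbols $w_1,w_2$, the function
\[
L^{-3}\sum_{k+l=r+r'}w_1(k)w_2(l)=\int_\Lambda\check w_1(X)\check w_2(X)e^{-i(r+r')\cdot X}dX
\]
has $\otimes$-norm at most $\|w_1\|_2\|w_2\|_2$. Write $\omega^\eps$ as a time integral. The part $t\ge1$ is then regular, since $\int_1^\infty\alpha_{t/2}^2dt\lesssim1$.

For $t\le1$ we write the exponent as $-t(2p^2-\lambda)$, with $p=(k-l)/2$ and $\lambda=2\kappa^2-4\eps^4$. Dropping the factor $u_\sigma(k)u_\tau(l)$ only affects terms with $|k|,|l|\le3$, so it changes $\Gamma$ by a regular function. By Poisson summation, what remains is
\[
\int_0^1dt\,e^{t\lambda}\sum_{y\in L\mathbb Z^3}e^{-i\kappa\cdot y}(8\pi t)^{-3/2}e^{-|x+y|^2/8t}.
\]
The sum over $y\ne0$ is regular. For $y=0$ we expand $e^{t\lambda}=1+t\lambda+O(t^2)$ in $\otimes$-norm. The first two terms give $G(x)-\lambda|x|/32\pi$, up to regular functions. The remainder differs from its value at $x=0$ by $O(|x|^2)$.

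The expansion now follows from Taylor's theorem for the regular parts, with $\gamma_L=(\Gamma-G)(0)$. This function is real and depends only on $r+r'$ and $r^2+r'^2$. Its convergence follows from the convergence of the Riemann sums in the decomposition above.
\end{proof}

Define $z(x)=e^{i\kappa\cdot x}-\Gamma*(Vf_\kappa)(x)-f_\kappa(x)$, so that
\begin{equation}\label{eq:Ups}
\Upsilon(x)=D[z(x)+f_\kappa(x)-e^{i\kappa\cdot x}].
\end{equation}
By Lemma~\ref{lem:scatt} we have $f_\kappa=1+i\kappa\cdot x-G*(Vf_\kappa)$, $\int V\zeta=0$ and $\int V|\zeta|\le C\eps^2$. Lemma~\ref{lem:Gamma} therefore gives, in $\otimes$-norm and for $|x|\le2\eps$,
\begin{equation}\label{eq:z}
z(x)=-8\pi a(\gamma_L+\gamma_L'\cdot x)-\tfrac12(\kappa\cdot x)^2+\frac{\kappa^2}{16\pi}\int|x-y|g(dy)+\tO(\eps^3).
\end{equation}
In particular $z(x)=-8\pi a\gamma_L+\tO(\eps^2)$ and $\|\Upsilon(x)\|\le C$.

Since $h^*_{-x/2,\tau}h^*_{x/2,\sigma}=D_{\sigma\tau}[e^{i\kappa\cdot x}]$, we have $Z=\Xi+\sM\psi+D[z]\psi$. Put $\theta_{\up\dn}=-\theta_{\dn\up}=\theta$ and $\theta_{\sigma\sigma}=0$, and note that $\sM^K_{\sigma\sigma}(0)=D_{\sigma\sigma}[\gamma_L]=0$. For $|x|\le\eps$ we obtain
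\begin{equation}\label{eq:Z}
Z_{\sigma\tau}(x)=\Xi_{\sigma\tau}(x)+\theta_{\sigma\tau}+(\sM-\sM^K)_{\sigma\tau}(x)\psi+\tO(\eps K\sqrt\nu).
\end{equation}
The third term has norm at most $C\sqrt{n_{K/2}}$. The vector $\theta$ lies in the spectral subspace $\{|\D|\le2K\}$, and \eqref{eq:orth} and \eqref{eq:kin} give
\begin{equation}\label{eq:thetab}
\|\theta\|^2\lesssim\nu,\qquad\||\D|\theta\|^2\lesssim\nu+\cS+\eps^2K.
\end{equation}

\section{The energy representation}\label{sec:square}

In this section we prove Proposition~\ref{pro:id}. We abbreviate $\sum_{\sigma,\tau}\int V(dx)$ by $\int_V$, and put $D_0=D_{\up\dn}[1]=h_\dn^*h_\up^*$.

\subsection{Completing the squares}

Let $\mathbb H_0=\sum_k\xi_kc_k^*c_k$ and $e_0=L^{-3}\sum_\sigma\sum_{k\in B_\sigma}k^2$. Then
\[
L^{-3}\langle\psi,H_N\psi\rangle=e_0-\eps^4n+L^{-3}\langle\psi,\mathbb H_0\psi\rangle+\tfrac12\int_V\|\Phi\|^2.
\]
The commutator $[\mathbb H_0,S]=\sum_k\xi_kc_k^*T_k$ is obtained from $S$ by removing the denominator. Thus
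\[
L^{-3}\sum_k\xi_k\langle c_k\psi,T_k\psi\rangle=-\tfrac12\int_V\langle p_{-x/2,\tau}p_{x/2,\sigma}\psi,\sF\psi\rangle.
\]
When we expand $\cS+\cV$, this cross term cancels against the corresponding one in $\cV$. We obtain the exact identity
\begin{gather}
L^{-3}\langle\psi,H_N\psi\rangle=e_0-\eps^4n+\cS+\cV+\cB(\psi),\label{eq:exact}\\
\cB(\psi)=\tfrac12\Re\int_V\big\langle(2\sM+2D[e^{i\kappa\cdot x}]-\sF)\psi,\sF\psi\big\rangle-L^{-3}\sum_k\xi_k\|T_k\psi\|^2.\nonumber
\end{gather}

\begin{lemma}\label{lem:TT}
We have $L^{-3}\sum_k\xi_k\|T_k\psi\|^2=-\frac12\int_V\langle\Upsilon\psi,\sF\psi\rangle+\tO(\eps^2n)$.
\end{lemma}

\begin{proof}
Expand $S^*S$ by \eqref{eq:vertex} and \eqref{eq:Wick}, with time variables $t,t'$. The operator $\sum_k\xi_kT_k^*T_k$ is obtained by weighting each term with the sum of $\xi$ over its matched pairs.

Consider the terms in which both particle pairs are matched. If we replace their weight by the sum of $\xi$ over all four legs of $S$, then $S$ becomes $[\mathbb H_0,S]$. By the definition of $\Upsilon$, these terms then contribute $-\frac12\int_V\langle\Upsilon\psi,\sF\psi\rangle$ per unit volume.

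Every remaining term has both matched and unmatched legs. Its expectation per unit volume is at most $\|m_\pi\|_\infty\|O_\pi\psi\|\|O'_\pi\psi\|$, with the weight included in one symbol. A weight on a hole leg is at most $2$. There are three cases.
\begin{itemize}
\item Exactly one particle pair is matched. Then all four particle legs can be freed by (R1) and (R2). A weight on the matched particle pair costs at most $1/(t+t')$. The bound is $Cn\beta_t^2\beta_{t'}^2(1+1/(t+t'))$.
\item No particle pair is matched. We free a matched hole pair and one particle leg on each side. The bound is $Cn\alpha_t\beta_t\alpha_{t'}\beta_{t'}$.
\item Both particle pairs are matched, and the weight sits on an unmatched hole leg. These terms come from the replacement above. We free a particle pair and an unmatched hole leg on each side. The bound is again $Cn\alpha_t\beta_t\alpha_{t'}\beta_{t'}$.
\end{itemize}
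Integration over $t$, $t'$ and the two measures $\mu$ gives $\tO(\eps^2n)$.
\end{proof}

By Lemma~\ref{lem:TT} and \eqref{eq:Ups},
\begin{equation}\label{eq:B}
\cB(\psi)=\tfrac12\Re\int_V\big\langle(2\sM+D[e^{i\kappa\cdot x}+z])\psi,D[f_\kappa]\psi\big\rangle+\tO(\eps^2n).
\end{equation}
On the support of $V$ we have $e^{i\kappa\cdot x}+z=1+\tO(\eps)$ and $f_\kappa=f(1+O(\eps))$ in $\otimes$-norm. Only particle momenta $|k|\le3$ contribute to the term with $\sM$, so the phases in $\sM(x)$ are $1+O(\eps)$ as well. By \eqref{eq:DD}, \eqref{eq:MD} and $D_{\sigma\sigma}[1]=0$,
\[
\cB(\psi)-\cB(\Omega)=8\pi a\big(\|D_0\psi\|^2-\|D_0\Omega\|^2+2\Re\langle\sM^K_{\up\dn}(0)\psi,D_0\psi\rangle\big)+\tO(\eps^2n).
\]
The same two bounds give $\|\theta\|^2=\|\sM^K_{\up\dn}(0)\psi\|^2+(8\pi a)^2\|D_{\up\dn}[\gamma_L]\Omega\|^2+\tO(\eps n)$. Therefore
\begin{equation}\label{eq:B2}
\cB(\psi)=\cB(\Omega)+(8\pi a)^3\|D_{\up\dn}[\gamma_L]\Omega\|^2+8\pi a\big(\mathcal W-\|\theta\|^2\big)+\tO(\eps^2n),
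\end{equation}
where $\mathcal W=\|(D_0+\sM^K_{\up\dn}(0))\psi\|^2-\|D_0\Omega\|^2$.

\subsection{The constant term}

For $\psi=\Omega$ there is no error in \eqref{eq:B}, and
\[
\cB(\Omega)=\frac1{2L^6}\sum_{\sigma,\tau}\sum_{r\in B_\sigma,\,r'\in B_\tau}\Re\int V(dx)\,\overline{(e^{i\kappa\cdot x}+z(x))}\,\big(f_\kappa(x)-\delta_{\sigma\tau}f_{-\kappa}(x)\big).
\]
We insert \eqref{eq:z} and use \eqref{eq:g} and \eqref{eq:re2}. Up to $\tO(\eps^4)$, the integral equals
\[
8\pi a-(8\pi a)^2\gamma_L+(4\pi a^2r_e+8\pi a_p^3)\kappa^2\quad\text{if }\sigma\ne\tau,\qquad16\pi a_p^3\kappa^2\quad\text{if }\sigma=\tau.
\]
The sum $L^{-6}\sum_{r,r'}\kappa^2$ converges to $\frac3{20}(k_\sigma^2+k_\tau^2)\rho_\sigma\rho_\tau$. By Appendix~\ref{app:int}, the regularization changes $I_2$ by $O(\eps^4)$ and each term of $I_3$ by $O(\eps)$. Thus
\begin{equation}\label{eq:const}
e_0+\cB(\Omega)=e_*-(8\pi a)^3I_3+\tO(\eps^4),\qquad\|D_{\up\dn}[\gamma_L]\Omega\|^2=\int_{r,r'}\gamma^2+O(\eps).
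\end{equation}

\subsection{Conclusion of Proposition \ref{pro:id}}

It remains to evaluate $\mathcal W$. Normal ordering and \eqref{eq:orth} give
\begin{multline}\label{eq:W}
\mathcal W=\|h_\dn h_\up\psi\|^2+\sum_{\sigma\ne\tau}\Big[\frac{N_\tau}{L^3}\big(\|p^K_\sigma\psi\|^2-\|h_\sigma\psi\|^2\big)-\|h_\tau p^K_\sigma\psi\|^2\\
+\langle h_\sigma p^K_\sigma\psi,h_\tau p^K_\tau\psi\rangle-2\Re\langle h_\tau h_\sigma p^K_\sigma\psi,h_\tau\psi\rangle\Big].
\end{multline}
The first term in the bracket is $O(n_{K/2})$, because there are as many particles as holes of each spin.

In the last term, Lemma~\ref{lem:Xi} replaces $h_\sigma p^K_\sigma$ by $Y=Y(v_\sigma,u^K_\sigma)$, at the cost $\tO(\mathfrak e\sqrt n)$. Write $h_\tau Y=[h_\tau,Y]+Yh_\tau$. The commutator is linear in creation operators, so it does not contribute, by \eqref{eq:orth}. Since $\|Y\|\le2\|T(u^K_\sigma)\|\lesssim\eps$, the other part is $\tO(\eps n)$.

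The remaining terms involve operators $Y=Y(v_\tau,w)$ with $w=v_\sigma$ or $w=u^K_\sigma$. By \eqref{eq:vertex}, $Y\psi$ is an integral over $dt\,d\mu$ of vectors $m_t(\D)O^*\psi$, where $O$ has two legs and $\|m_t\|_\infty\le\|ve^{-t\xi}\|_1\le\beta_{t/2}^2$. We apply \eqref{eq:Wick} to $\langle O^*\psi,(\overline{m_t}m'_{t'})(\D)O'^*\psi\rangle$. A matching $\pi$ contributes at most
\[
\|m_t\|_\infty\|m'_{t'}\|_\infty\|m_\pi\|_1\|O_\pi\psi\|\|O'_\pi\psi\|.
\]
If $\pi$ is incomplete, this is at most $n\beta_{t/2}^2\beta_{t'/2}^2\alpha_t\alpha_{t'}$. Hence, for any two such operators,
\begin{equation}\label{eq:YY}
\langle Y\psi,Y'\psi\rangle=\langle Y\Omega,Y'\Omega\rangle+O(\eps^2n).
\end{equation}

Now $Y\Omega=h_\tau c(w)S\Omega$ is linear in the amplitude $s$ of \eqref{eq:S}. By the Cauchy--Schwarz inequality in the momentum of the annihilated hole, its norm is at most $C\|s\|_2$, where $\|s\|_2^2=L^{-9}\sum|s|^2$. Moreover,
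\[
|s+8\pi a\omega^\eps|\le C\eps\min\big(1,\eps(1+|k|)\big)\omega^\eps.
\]
By Appendix~\ref{app:int}, $\|\omega^\eps\|_2\le C$, and $\omega^\eps\le Ck^{-2}$ for $|k|\ge4$. So $\|Y\Omega\|\le C\eps$. We may replace $s$ by $-8\pi a\omega^\eps$ and $u^K$ by $u$, at the cost $O(\eps K^{-1/2})$ in norm.

After this replacement the equal-spin part of $S$ vanishes by antisymmetry. The vectors $h_\up p_\up S\Omega$ and $h_\dn p_\dn S\Omega$ are then orthogonal, since they contain excitations of different spins. The squared norms of $h_\dn h_\up S\Omega$, $h_\dn p_\up S\Omega$ and $h_\up p_\dn S\Omega$ are $(8\pi a)^2$ times Riemann sums for the last three integrals in \eqref{eq:I}, with $\omega^\eps$ in place of $\omega$.

By \eqref{eq:YY}, $\|Y\psi\|\le C\eps$. Also $\|h_\tau c(w)\psi\|\le\sqrt n$. Lemma~\ref{lem:Xi} therefore gives
\[
\mathcal W=(8\pi a)^2\Big(I_3-\int_{r,r'}\gamma^2\Big)+\tO\big(\mathfrak e\sqrt\nu+\eps n+n_{K/2}+\eps^2K^{-1/2}\big).
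\]
By \eqref{eq:n}, $\eps$ times this error is $\tO(\cE)$. Together with \eqref{eq:exact}, \eqref{eq:B2} and \eqref{eq:const}, this proves Proposition~\ref{pro:id}.\qed

\section{Lower bound on the squares}\label{sec:low}

We prove Proposition~\ref{pro:low}. We drop the equal-spin terms of $\cV$ and put $\vartheta(x)=\cos(x\cdot\D/2)\theta$. Since $\|Z_{\up\dn}-f\vartheta\|^2\ge0$ and $\|\vartheta\|\le\|\theta\|$,
\[
\cV\ge2\Re\int g(dx)\langle\vartheta(x),Z_{\up\dn}(x)\rangle-\|\theta\|^2\int gf.
\]
We insert \eqref{eq:Z} and use $\|\vartheta-\theta\|\le\eps K\|\theta\|$. The vector $(\sM-\sM^K)\psi$ lies in $\{|\D|\ge K/2-1\}$, where $\vartheta$ has norm at most $C\sqrt{n_{K/4}}$. It therefore contributes $O(\eps n_{K/4})=O(\cE)$. Next,
\[
2\int g(dx)\cos\big((k+l)\cdot x/2\big)e^{i(k-l)\cdot x/2}=\hat g(k)+\hat g(l).
\]
Hence
\begin{equation}\label{eq:Vlow}
\cV\ge\Big(16\pi a-\int gf\Big)\|\theta\|^2-|\mathcal J_\up|-|\mathcal J_\dn|-\tO(\cE),
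\end{equation}
where $\mathcal J_\sigma=\langle\theta,\Xi(\hat gu_\tau,u_\sigma)\rangle$ and $\tau$ is the spin opposite to $\sigma$.

Split $\hat gu_\tau=w_<+w_>$ according to $|l|\le4K$ and $|l|>4K$. In the term with $w_<$, only momenta $|k|\le6K$ of $u_\sigma$ contribute. By Lemma~\ref{lem:Xi} this term is $\tO(\eps\mathfrak e\sqrt\nu)$. For $w_>$ we use \eqref{eq:Xi} and Lemma~\ref{lem:T}(iv), which bounds the term containing $T$ by $\tO(\eps^2\nu)$. Thus
\[
\mathcal J_\sigma=\langle c(w_>)^*\theta,A(u_\sigma)\psi\rangle+\tO(\cE).
\]

The vector $c(w_>)^*\theta$ lies in $\{|\D|\ge2K\}$. Its component in $\{|\D|\le6K\}$ involves only $|l|\le8K$, and so has norm at most $C\eps K^{3/2}\|\theta\|$. Since $\xi_k\ge K^2$ for $|k|\ge 2K$, this component contributes $\tO(\eps\sqrt{K\cS^<\nu})$. The other component contributes at most
\[
\sqrt{\cS_\sigma^>}\,\big\|\ind(|\D|>6K)(\D^2-1)^{-1/2}c(w_>)^*\theta\big\|,
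\]
where $\cS^>_\sigma$ is the part of $\cS^>$ with spin $\sigma$.

Put $\phi=w_>/l^2$. From $[\D_j,c(\phi)^*]=-c(l_j\phi)^*$ we get
\[
c(w_>)^*\theta=\D^2c(\phi)^*\theta-2\sum_j\D_jc(\phi)^*\D_j\theta+c(\phi)^*\D^2\theta,
\]
as well as $\||\D|c(\phi)^*\theta\|\le\||l|\phi\|_2\|\theta\|+\|\phi\|_2\||\D|\theta\|$. Since $k^2(k^2-1)^{-1/2}\le|k|+1$ for $|k|\ge2$, the norm above is at most
\[
\||l|\phi\|_2\|\theta\|+C\|\phi\|_2\big(\|\theta\|+\||\D|\theta\|\big).
\]
For large $L$ we have $\||l|\phi\|_2^2\le2\int g\varphi$ by \eqref{eq:g}, and $\|\phi\|_2\le C\eps K^{-1/2}=C\eps^{9/8}$. With \eqref{eq:thetab} and the Cauchy--Schwarz inequality, we conclude that
\begin{align*}
|\mathcal J_\sigma|&\le\Big(2\cS^>_\sigma\int g\varphi\Big)^{1/2}\|\theta\|+\tO\Big(\eps^{9/8}\sqrt{\cS^>(\nu+\cS+\eps^2K)}+\cE\Big)\\
&\le(1-\eps^{5/8})\cS^>_\sigma+\tfrac12\|\theta\|^2\int g\varphi+\tfrac14\eps^{5/8}\cS^>+\tO(\cE).
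\end{align*}
We insert this in \eqref{eq:Vlow} and use $\int gf+\int g\varphi=8\pi a$. This proves Proposition~\ref{pro:low}.\qed

\section{The trial state}\label{sec:trial}

We prove Proposition~\ref{pro:trial}. The vector $e^S\Omega$ is annihilated by all $A_k$, but it has $Z_{\up\dn}\approx\theta$ instead of $f\theta$. We add a term to the exponent to correct this.

\subsection{Construction}

Let $\ell=\eps^{3/4}$ and $\eta=(\varphi-a/\ell)_+$. This function is supported in $\{|x|\le\ell\}$, and
\begin{equation}\label{eq:eta}
\|\eta\|_{L^1}\le C\eps^{5/2},\quad\|\eta\|_{L^2}\le C\eps^{11/8},\quad2\|\nabla\eta\|^2_{L^2}\le\int g\varphi,\quad|\eta-\varphi|\le\eps^{1/4}.
\end{equation}
In analogy with \eqref{eq:theta}, define
\[
\Theta=h_\dn^*T(u^K_\up)+T(u^K_\dn)h^*_\up-8\pi aD_{\up\dn}[\gamma_L].
\]
It is an even polynomial in the $c_k^*$ with $|k|\le K+2$, and it changes the momentum by at most $2K$. By Lemma~\ref{lem:T}(iv), $\|\Theta\|\lesssim\eps$. Let
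\[
S'=-\iint\eta(X-X')\,p^*_{X\up}p^*_{X'\dn}\Theta_X\,dXdX',\qquad\psi=\frac{e^{S+S'}\Omega}{\|e^{S+S'}\Omega\|}.
\]
The exponent conserves $N_\up$, $N_\dn$ and the momentum. The series terminates, because each factor creates holes. Its sum is nonzero, because its overlap with $\Omega$ is $1$. It is a finite sum of products of plane waves and two-body functions. The latter are continuous and in $H^1$, by Lemma~\ref{lem:scatt} and the proof of Lemma~\ref{lem:Gamma}. So $\psi$ is admissible.

Put $T'(w)=[c(w),S']$. Since $S+S'$ is an even polynomial in creation operators, we have the exact relation
\begin{equation}\label{eq:CC}
A(w)\psi=T'(w)\psi.
\end{equation}

\subsection{The kinetic square}

Write $T'=T'_1+T'_2$, where $T'_2$ comes from the commutator with $\Theta_X$. Then $T'_1(w)\psi=\sum_\sigma(wu_\sigma)(\D)U_\sigma\psi$, with
\[
U_\up=-\int\eta(y)p^*_{y\dn}\,dy\ \Theta,\qquad U_\dn=\int\eta(y)p^*_{y\up}\Theta_y\,dy.
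\]
Expanding $\Theta_y\psi=e^{iy\cdot\D}\Theta\psi$ in powers of $y$ shows that
\[
\Big\|\int\eta'(y)p^*_{y\up}\Theta_y\psi\,dy\Big\|\le e^{6K\ell}\|\eta'\|_{L^2}\|\Theta\psi\|
\]
for every $\eta'$ supported in $\{|y|\le\ell\}$. The same holds for operator norms, by Bernstein's inequality for the trigonometric polynomial $y\mapsto\Theta_y$. We use this with $\eta'=\eta$ and $\eta'=\partial_j\eta$. Since $i\D U_\sigma\psi=\nabla_X(U_\sigma)_X\psi|_{X=0}$, we get
\begin{equation}\label{eq:U}
\|U_\sigma\|\lesssim\eps^{19/8},\qquad\||\D|U_\sigma\psi\|\le\|\nabla\eta\|_{L^2}\|\Theta\psi\|+\tO(\eps^2).
\end{equation}

To treat $T'_2$ we write $S'=-\int b_X^*\Theta_XdX$, where
\[
b=L^{-3}\sum_{|q|\le2K}b_q,\qquad b_q=\sum_{k+l=q}\hat\eta(l)u_\dn(l)u_\up(k)c_{l\dn}c_{k\up}.
\]
The restriction on $q$ is allowed by momentum conservation. We have $b_qb_q^*\le b_q^*b_q+L^3\|\eta\|_{L^2}^2$ and $\|b\psi\|\le\|c(\hat\eta u_\dn)p_\up\psi\|\le\|\eta\|_{L^2}$. Hence $\|b^*\psi\|\le CK^{3/2}\|\eta\|_{L^2}\le C\eps$.

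Let $|w|\le1$, and consider $T'_2(w)\psi=-\int[c(w),\Theta_X]b_X^*\psi\,dX$. If $c(w)$ is contracted with an explicit factor $h^*$ in $\Theta$, we get a vector of the form $(wv_\tau)(\D)T(u^K_\sigma)b^*\psi$, of norm $\tO(\eps^2)$. The term $D[\gamma_L]$ is treated in the same way. If $c(w)$ is contracted with $T(u^K)$, then by \eqref{eq:vertex} we get an integral over $dt\,d\mu$ of vectors
\[
m_1(\D)\,O^*\,m_2(\D)\,h^*b^*\psi.
\]
Here $|m_1|,|m_2|\le1$, and $O$ has two legs, at most one of which is a particle leg. So $\|O\|\le\alpha_t\beta_t$. Altogether, $\|T'_2(w)\psi\|\lesssim\eps^2$. Moreover, $T'_2(w)=0$ if $w$ is supported in $\{|k|\ge2K\}$.

By \eqref{eq:CC} and \eqref{eq:U}, it follows that
\begin{equation}\label{eq:A}
\|A(1)\psi\|\lesssim\eps^2,\qquad n\lesssim\eps^2,\qquad\|\theta-\Theta\psi\|\lesssim\eps^2.
\end{equation}
Using $\xi_k\le k^2+2$ and \eqref{eq:eta}, we also get $\sqrt\cS\le(\int g\varphi)^{1/2}\|\theta\|+\tO(K\eps^2)$. Since $\|\theta\|\lesssim\eps$,
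\begin{equation}\label{eq:Sup}
\cS\le\|\theta\|^2\int g\varphi+\tO(\eps^{13/4})\lesssim\eps^3.
\end{equation}

\subsection{The potential square and the densities}

Split $p=p^<+p^>$, with symbols $u^<=u^{4K}$ and $u^>=u-u^{4K}$. Then $\|p^<\|\le CK^{3/2}$, and $p^>$ commutes with $\Theta$. The kernel $\check u^>$ is a delta function plus a function with $L^1$ norm $O(1)$ and sup norm $O(K^3)$. By Lemma~\ref{lem:T}(iv) and \eqref{eq:U}, the operators $\widetilde T=[p^>,S+S']$ have norm $\tO(\eps)$.

Consider $\Xi_{\sigma\tau}(x)$. By antisymmetry, \eqref{eq:Xi} and \eqref{eq:A}, its parts containing a factor $p^<$ are $\tO(K^{3/2}\eps^2)$. By \eqref{eq:CC}, the part with two factors $p^>$ equals $Y'\psi-\widetilde Tp^>\psi=Y'\psi+\tO(\eps^2)$, where $Y'=\{p^>,[p^>,S']\}$. For equal spins $Y'=0$. For opposite spins we have, in operator norm,
\[
\{p^>_{y\dn},[p^>_{x\up},S']\}=-\eta(x-y)\Theta_x+\tO\big(\eps K^3\|\eta\|_{L^1}\big).
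\]
With \eqref{eq:eta} and \eqref{eq:A} this gives $\Xi_{\sigma\tau}(x)=-\varphi(x)\theta_{\sigma\tau}+\tO(\eps^{5/4})$ for $|x|\le\eps$. Since $n_{K/2}\lesssim\eps^{9/4}$ by \eqref{eq:n}, formula \eqref{eq:Z} becomes
\begin{equation}\label{eq:Ztrial}
Z_{\sigma\tau}(x)=f(x)\theta_{\sigma\tau}+\tO(\eps^{9/8}).
\end{equation}
Consequently
\[
\cV\le\|\theta\|^2\int gf+\tO\Big(\eps^{17/8}\int g+\eps^{9/4}\int V\Big)=\|\theta\|^2\int gf+\tO(\eps^{25/8}).
\]
Adding \eqref{eq:Sup} gives the bound on $\cS+\cV$.

The first bound in \eqref{eq:dens} follows from \eqref{eq:Ztrial} and $\|\sF(x)\|\le Cf(x)$. For the second, write each field operator as $h^*+p^<+p^>$. Move the factors $h^*$ to the left and bound them by $1$. Terms with at most one factor $p^>$ then have norm at most $C(1+K^3\sqrt n)\lesssim1$.

For the other terms put $\widetilde Y=\{p^>,\widetilde T\}$. This operator commutes with $p^>$. It differs from a translate of $\Upsilon$ by $Y'$ and by terms $Y(u^<,\cdot)$, whose norms are $\tO(\eps K^{3/2})$. All distances are at most $2\eps$, so $\|\widetilde Y\|\le C$. By \eqref{eq:CC}, a product of two or three factors $p^>$ acts on $\psi$ as a sum of products of $\widetilde T$ and $\widetilde Y$. At most one factor $p^<$ remains, and it costs $CK^{3/2}$. This proves \eqref{eq:dens}, and completes the proof of Proposition~\ref{pro:trial}.\qed

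\section{Deleting close pairs}\label{sec:del}

We prove Proposition~\ref{pro:del}. If $f\ge\delta$ almost everywhere, then $V$ is integrable by \eqref{eq:a}, and we take $V_\delta=V$. Otherwise $\{f<\delta\}$ is a ball of radius $r_\delta$, and $r_\delta\le\eps$ because $a\le R=\eps/2$. On every set where $f$ is bounded away from zero, $V$ is integrable. Hence the radial profile of $f$ is $C^1$ near $r_\delta$. Define
\[
V_\delta=V\ind(|x|>r_\delta)+2\delta^{-1}f'(r_\delta)\,\Sigma,\qquad J=\min(f/\delta,1),
\]
where $\Sigma$ is the surface measure on $\{|x|=r_\delta\}$.

The function $f_\delta=\max(f,\delta)$ solves $2\Delta f_\delta=V_\delta f_\delta$. Thus $V_\delta$ has scattering length $a$, and $\delta\int V_\delta\le8\pi a$. Since $f_\delta\ge f$, the effective range does not increase. Using $\zeta$ as a trial function in \eqref{eq:a}, we see that $8\pi a_p^3$ increases by at most $(4\eps\delta)^2\int V_\delta\le C\delta\eps^3$. Hence $e_*(V_\delta)\le e_*(V)+C\delta\eps^3$. The equation for $f$ also gives, for $w\in H^1\cap L^\infty$,
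\begin{equation}\label{eq:J}
\int\big(2\nabla J\cdot\nabla(Jw)+VJ^2w\big)=\int V_\delta w.
\end{equation}

Given the positions, we mark each pair $ij$ independently with probability $1-J_{ij}^2$, where $J_{ij}=J(x_i-x_j)$. We then delete every particle that belongs to a marked pair. In formulas, for a graph $\mathcal G$ on $\{1,\dots,N\}$ put
\[
W_{\mathcal G}=\prod_{ij\in\mathcal G}(1-J_{ij}^2)^{1/2}\prod_{ij\notin\mathcal G}J_{ij},\qquad\text{so that}\quad\sum_{\mathcal G}W_{\mathcal G}^2=1.
\]
Let $I$ be the set of isolated vertices of $\mathcal G$, and let $N'_\sigma$ be the number of those with spin $\sigma$. Let $\mathbb E$ denote the expectation with respect to $W_{\mathcal G}^2|\psi|^2$.

The function $W_{\mathcal G}\psi$ is antisymmetric in the variables indexed by $I$. We fix the other variables, apply the variational principle, integrate, and sum over $\mathcal G$. If $i\in I$, then $W_{\mathcal G}=F_iW_{\mathcal G\setminus i}$, where $F_i=\prod_{j\ne i}J_{ij}$ and the second factor does not depend on $x_i$. Therefore
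\begin{equation}\label{eq:EE}
\mathbb E\,E_L(N'_\up,N'_\dn)\le\sum_i\int\Big(|\nabla_i(F_i\psi)|^2+\frac12\sum_{j\ne i}V(x_i-x_j)F_i^2|\psi|^2\Big).
\end{equation}
Let $F_{ij}=\prod_{k\ne i,j}J_{ik}$. The product rule gives
\[
|\nabla_i(F_i\psi)|^2=F_i^2|\nabla_i\psi|^2+\sum_{j\ne i}\nabla_iJ_{ij}\cdot\Big(\nabla_i\big(J_{ij}F_{ij}^2|\psi|^2\big)-F_i|\psi|^2\nabla_iF_{ij}\Big).
\]
We apply \eqref{eq:J} in the variable $x_i$ with $w=F_{ij}^2|\psi|^2$, and use $0\le J\le1$. The right-hand side of \eqref{eq:EE} is then at most
\[
\langle\psi,H_N(V_\delta)\psi\rangle+\sum_{i,j,k\text{ distinct}}\int|\nabla J_{ij}||\nabla J_{ik}||\psi|^2.
\]
Since $J$ is radial and monotone, $\|\nabla J\|_{L^1}\le4\pi\eps^2$. So the last sum is bounded by $L^3$ times the three-body term in \eqref{eq:del}. Moreover,
\[
\mathbb E(N-|I|)\le\sum_{i\ne j}\int(1-J_{ij}^2)|\psi|^2\le L^3\sum_{\sigma,\tau}\int_{\{f<\delta\}}\|\Phi_{\sigma\tau}(x)\|^2dx.
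\]

It remains to account for the deleted particles. Putting each particle in its own cube shows that $0\le e\le C$ on $[0,1]^2$. By convexity, lowering the densities from a point of $[0,\frac12]^2$ by a total amount $\lambda$ lowers $e$ by at most $C\lambda$. The locally uniform convergence in \eqref{eq:e} now gives
\[
L^{-3}\,\mathbb E\,E_L(N'_\up,N'_\dn)\ge e(\rho_\up,\rho_\dn)-CL^{-3}\,\mathbb E(N-|I|)-o(1)_{L\to\infty}.
\]
This proves \eqref{eq:del}.\qed

\section{Conclusion of Theorem \ref{thm}}\label{sec:concl}

\emph{Lower bound.} Let $V$ first be bounded. Choose a ground state $\psi$ that is an eigenvector of $\mathbb P$; it is admissible by elliptic regularity. By \eqref{eq:n} with $\lambda=\eps^{3/2}$,
\[
\eps^{13/8}\nu\lesssim\eps^{25/8}+\eps^{1/8}\cS^<+\eps\cS^>.
\]
Also $\eps\sqrt{K\cS^<\nu}\le\eps^{1/8}\cS^<+\eps^{13/8}\nu$. Hence $\cE\lesssim\eps^{25/8}+\eps^{1/8}\cS^<+\eps\cS^>$. For small $\eps$, the last two terms are absorbed by the positive terms in Proposition~\ref{pro:low}. With Proposition~\ref{pro:id} and $L\to\infty$, we obtain
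\[
e(\rho_\up,\rho_\dn)\ge e_*-\tO(\eps^{25/8}).
\]
For general $V$ we apply this to $\min(V,M)\le V$ and let $M\to\infty$. The constants do not depend on $M$, and $a$, $a_p$ and $a^2r_e$ converge (Appendix~\ref{app:scatt}).

\medskip
\noindent\emph{Upper bound.} Take $\delta=\eps^{1/8}$ in Proposition~\ref{pro:del}, and let $\psi$ be the state of Proposition~\ref{pro:trial} for $V_\delta$. For this state $\cE\lesssim\eps^{25/8}$. Proposition~\ref{pro:id} gives
\[
L^{-3}\langle\psi,H_N(V_\delta)\psi\rangle\le e_*(V_\delta)+\tO(\eps^{25/8})\le e_*(V)+\tO(\eps^{25/8}).
\]
On $\{f<\delta\}$ the scattering solution of $V_\delta$ equals $\delta$. By \eqref{eq:dens}, the other two terms in \eqref{eq:del} are therefore $\tO(\delta^2\eps^3+\eps^4K^3)=\tO(\eps^{13/4})$.

We have shown that $|e-e_*|\le C|\log\eps|^C\eps^{3+1/8}\le C\eps^{3+1/9}$ when $k_F=1$. Scaling back proves Theorem~\ref{thm}.\qed

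\appendix
\section{The scattering solutions}\label{app:scatt}

We prove Lemma~\ref{lem:scatt}. The minimizers in \eqref{eq:a} are unique by strict convexity. Hence $f$ is radial, $\zeta_j$ is $x_j$ times a radial function, and truncation shows that $0\le f\le1$. Comparison with hard spheres shows that $a$ and $a_p$ are at most the radius of the support of $V$.

Let $V$ be soft. The Euler--Lagrange equations are $\varphi=G*g$ and $x_j-\zeta_j=G*(V\zeta_j)$. Inserting them in \eqref{eq:a} gives \eqref{eq:g}. By Newton's theorem, $f$ is continuous and nondecreasing, and $f\ge1-a/|x|$ with equality for $|x|\ge\eps$. For $|x|\ge\eps$ we also have $\zeta_j=x_j(1-a_p^3/|x|^3)$. So $|\zeta_j|\le2\eps\le4\eps f$ on $\{|x|=2\eps\}$, and the maximum principle extends $|\zeta_j|\le4\eps f$ to the ball. The functions $G*(4\eps g\pm V\zeta_j)$ are lower semicontinuous with a continuous sum, so both are continuous.

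For \eqref{eq:re2}, write the integrand in \eqref{eq:re} as $2(\varphi-a/|x|)+(a^2/|x|^2-\varphi^2)$. Since $\hat\varphi=\hat g/2k^2$,
\begin{gather*}
\int\Big(\varphi-\frac a{|x|}\Big)=-\frac1{12}\int|x|^2g(dx),\\
\int\Big(\frac{a^2}{|x|^2}-\varphi^2\Big)=\int_k\frac{\hat g(0)^2-\hat g(k)^2}{4k^4}=\frac1{32\pi}\iint|x-y|\,g(dx)g(dy).
\end{gather*}

Finally, let $V$ satisfy Assumption~\ref{asu}, and let $f_M,\zeta_M$ be the minimizers for $\min(V,M)$. Then $1-f_M$ and $x-\zeta_M$ are bounded in $\dot H^1$. By Fatou's lemma, every weak limit point gives the minimizers for $V$, and the minima converge. Hence $f_M\to f$ and $\zeta_M\to\zeta$ in $L^2_{\rm loc}$. It follows that $a$, $a_p$ and $a^2r_e$ converge, and that the pointwise bounds pass to the limit.

\section{Estimates of the integrals in \eqref{eq:I}}\label{app:int}

Let $k_F=1$. The denominator of $\omega$ is at least $|k^2-k_\up^2|+|r^2-k_\up^2|+|r'^2-k_\dn^2|$. For $|k|\le4$, the image of Lebesgue measure under each of these three functions has a bounded density. For $|k|\ge4$ we have $\omega\le Ck^{-2}$, and the integrand of $\gamma$ is $O(k^{-4})$. Therefore
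\[
\int_{r,r',k}\omega^s\le C_s\qquad\text{for }\tfrac32<s<3,
\]
uniformly in the densities. The same holds for equal spins. The Cauchy--Schwarz inequality in the inner variable, which ranges over a bounded set apart from the tail of $\gamma$, shows that all integrals in \eqref{eq:I} are bounded by $C$.

Adding $4\eps^4$ to the denominator changes $\omega$ by at most $\min(4\eps^4\omega^2,\omega)\le C\eps\omega^{5/4}$. The cases $s=2$ and $s=5/2$ show that $I_2$ changes by $O(\eps^4)$, and each term of $I_3$ by $O(\eps)$.

In \cite{GHNS1} the Huang--Yang term is written with the subtraction $1/(2|k-r|^2)$ in place of our $1/(2|k-r+\kappa|^2)$. The difference of the two has integral $O(1/s)$ over $\{|k-r|\le s\}$. Letting $s\to\infty$ identifies $(8\pi a)^2I_2$ with the integral evaluated in \cite[Appendix B]{GHNS1}.

\end{document}
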